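\documentclass[12pt]{amsart}

\usepackage[a4paper,left=2.2cm,right=2.2cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=cyan,linkcolor=blue}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FK}{\mathcal{FK}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ov}{\overline}
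\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[The sixth Fomin--Kirillov algebra]{On the sixth Fomin--Kirillov algebra and the exponents of $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The degrees and multiplicities of all defining relations of the Nichols algebra attached to the Fomin--Kirillov algebra $\FK_6$ are determined. Besides the quadratic relations, there is one relation in each degree $2k$ with $k>1$ prime to $30$, one in each degree divisible by $60$, and no other. It follows that $\FK_6$ is a central extension of its Nichols algebra by a polynomial algebra with generators in exactly these degrees. The proof identifies the homology of the Nichols algebra with the intersection cohomology of spaces of $E_8$-instantons with icosahedral symmetry.
\end{abstract}

\maketitle

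\section{Introduction}

\subsection{Notation}
We work over $\C$. Write $\Sigma=\Sym_6$, and $e$ for its identity element. Let $V$ be the Yetter--Drinfeld module over $\Sigma$ spanned by elements $x_{ij}=-x_{ji}$, $1\le i\ne j\le 6$, where $x_{ij}$ has group degree $(ij)$ and $\Sigma$ permutes the indices. Let $\B=T(V)/I$ be its Nichols algebra. The Fomin--Kirillov algebra $\FK_6$ \cite{FK99} is the quotient of $T(V)$ by the quadratic part of $I$, which is spanned by
\[
x_{ij}^2,\qquad x_{ij}x_{kl}-x_{kl}x_{ij},\qquad x_{ij}x_{jk}+x_{jk}x_{ki}+x_{ki}x_{ij}
\]
for distinct $i,j,k,l$. Thus there is a surjection of graded braided Hopf algebras
\[
\pi:\FK_6\longrightarrow\B .
\]

A minimal set of defining relations of $\B$ corresponds to a homogeneous basis of
\[
R=\bigoplus_{n\ge2}R_n=I/(VI+IV)\cong\Tor_2^{\B}(\C,\C).
\]
A subscript $n,g$ denotes the component of degree $n$ and group degree $g$. A Yetter--Drinfeld module is called \emph{trivial} if it has group degree $e$ and $\Sigma$ acts trivially on it.

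\subsection{Main results}
For $m\le5$ the algebra $\FK_m$ is finite-dimensional and equals its Nichols algebra; see \cite{FK99,GGI11}. Zhang \cite{Zha26} found by computer a primitive element of degree $14$ in $\FK_6$, and deduced that $\FK_6$ is infinite-dimensional and that $\pi$ is not injective. This raises the questions of why the degree is $14$ and of what else lies in $\ker\pi$. Put
\begin{align*}
\cD&=\{2k: k>1,\ \gcd(k,30)=1\}\cup\{60m:m\ge1\}\\
&=\{14,22,26,34,38,46,58,60,62,74,\dots\}.
\end{align*}
The positive integers prime to $30$ are the exponents of the affine Lie algebra of type $E_8$.

\begin{theorem}\label{thm:relations}
Let $n>2$. If $n\in\cD$, then $R_n$ is one-dimensional and trivial. Otherwise $R_n=0$.
\end{theorem}

This determines how $\FK_6$ differs from its Nichols algebra.

\begin{theorem}\label{thm:FK}
The algebra $\FK_6$ is free over a central Hopf subalgebra $K=\C[r_n:n\in\cD]$, a polynomial algebra with $\deg r_n=n$ which is trivial as a Yetter--Drinfeld module. The elements $r_n$ generate $\ker\pi$, and the Hilbert series satisfy
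\[
H_{\FK_6}(t)=H_{\B}(t)\prod_{n\in\cD}\frac1{1-t^n}.
\]
The space of primitive elements of $\FK_6$ of degree $n>1$ is zero for $n\notin\cD$ and has dimension at most one for $n\in\cD$. It is nonzero for $n=14,22,26,34,38,46,58$.
\end{theorem}

In particular, Zhang's element is central and $\Sym_6$-invariant, and it spans the lowest component of $\ker\pi$. Its degree is twice the second exponent of $E_8$.

Our approach is geometric, and so also responds to the request in \cite{Zha26} for a geometric interpretation. The group $\Sym_6$ is the centralizer of an icosahedral subgroup $\Gamma$ of $E_8$. It is therefore the automorphism group of a $\Gamma$-equivariant $E_8$-bundle on $\PP^1$, and a one-parameter family of such bundles with $n$ degenerations gives a branched cover of degree six. These families form a smooth space $Y_n$, which has an Uhlenbeck partial compactification $\ov Y_n$. Let $\ov Y_n(g)$ be the part with total monodromy $g$.

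\begin{theorem}\label{thm:geometry}
For all $i$, $n$ and $g\in\Sigma$ there is an isomorphism
\[
\Tor_i^{\B}(\C,\C)_{n,g}\cong\IH^{n-i}\bigl(\ov Y_n(g)\bigr).
\]
\end{theorem}

The relations of degree $2k$ correspond to families of equivariant rational curves in the projectivized minimal nilpotent orbit of $E_8$. Those of degree $60m$ come from the singularities of $\ov Y_n$.

The connection between Nichols algebras and Hurwitz spaces is due to Ellenberg, Tran and Westerland \cite{ETW17}, and we use it in the form given by Kapranov and Schechtman \cite{KS20}. The model for Theorem~\ref{thm:geometry} is the work of Chang \cite{Cha23}, who treats $\FK_m$ for $m\le5$ by means of prehomogeneous vector spaces. The subgroup $\Gamma\times\Sym_6\subset E_8$ was found by Borovik \cite{Bor89}. Section~\ref{sec:compact} adapts ideas of Braverman, Finkelberg, Gaitsgory and Kazhdan \cite{BFG06,BFK12}, and the dimension count of Section~\ref{sec:bundles} was suggested by the monopole formula for Coulomb branches \cite{BFN18}. That $\B$ is infinite-dimensional was proved by Andruskiewitsch et al.\ \cite{AAHLRV26}. We use neither their result nor Zhang's computation.

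We do not obtain the relations as explicit sums of words. Theorem~\ref{thm:FK} gives the ratio of the two Hilbert series, but we do not compute either series separately.

\vspace{1em}
\noindent{\bf AI.} This paper was written by an AI system. The proofs use no computer calculation.

\section{Icosahedral bundles}\label{sec:bundles}

The aim of this section is to bound the dimension of the space of bundles which degenerate at a single point, and to find all cases in which the bound is attained.

\subsection{The icosahedral group in $E_8$}
Let $G$ be the simple group of type $E_8$, with Lie algebra $\g$. We identify weights with coweights, number the fundamental weights $\omega_i$ as in Bourbaki, and write $\theta=\omega_8$ for the highest root. Let $X\subset\PP(\g)$ be the $G$-orbit of a root line.

Let $\Gamma\subset\mathrm{PGL}_2$ be the icosahedral group, acting on $C=\PP^1$. There are three \emph{special} orbits, with stabilizers of orders $d=2,3,5$, and all other orbits are free. An equivariant line bundle on $C$ is determined by its degree, which is even. A stabilizer of order $d$ acts trivially on the fibre of $\cO(2k)$ if and only if $d\mid k$. For an equivariant vector bundle $\cT$ we put $\chi(\cT)=\dim H^0(\cT)^\Gamma-\dim H^1(\cT)^\Gamma$.

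We use the following facts.
\begin{enumerate}
\item[(a)] The nilpotent class $E_8(a_7)$ defines a homomorphism $\mathrm{PGL}_2\to G$ with centralizer $\Sym_5$. The centralizer in $G$ of a transposition has type $E_7A_1$, and that of a $5$-cycle has type $A_4A_4$. The map from $\mathfrak{sl}_2$ to each factor $A_1$ or $A_4$ is principal \cite{Som98}.
\item[(b)] The restriction $\psi:\Gamma\to G$ is regular, and is the only regular homomorphism up to conjugacy \cite{Lus03}. Regularity means that elements $\gamma$ of orders $2,3,5$ have centralizers $Z(\gamma)$ of types $D_8$, $A_8$, $A_4A_4$, or equivalently that $\g^\Gamma=0$.
\item[(c)] The centralizer of $\psi(\Gamma)$ is isomorphic to $\Sym_6$ \cite{Bor89,FG98}.
\end{enumerate}
We identify this centralizer with $\Sigma$ so that $\Sym_5$ is a point stabilizer. For $\gamma$ of order $2,3,5$, each eigenspace of $\gamma$ in $\g$ with eigenvalue different from $1$ is a minuscule $Z(\gamma)$-module. Its projectivization meets $X$ in the closed orbit, which has dimension $28,18,10$ respectively.

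For $\gamma$ of order $d\in\{1,2,3,5\}$, let $\varrho_d$ be the dominant conjugate of half the sum of the positive roots of $Z(\gamma)$. Applying simple reflections gives
\[
\varrho_1=\omega_1+\dots+\omega_8,\qquad \varrho_2=\omega_1+\omega_4+\omega_6+\omega_8,\qquad \varrho_3=\omega_4+\omega_7,\qquad \varrho_5=\omega_5 .
\]
The $2\varrho_d$ are the weighted Dynkin diagrams of the distinguished classes $E_8$, $E_8(a_4)$, $E_8(a_6)$, $E_8(a_7)$. Our estimates rest on the positivity of
\[
\xi:=\varrho_1-\varrho_2-\varrho_3-\varrho_5
=2\alpha_1+3\alpha_2+4\alpha_3+5\alpha_4+4\alpha_5+3\alpha_6+2\alpha_7+\alpha_8 .
\]
The dominant weights $\lambda$ with $\langle\xi,\lambda\rangle\le2$ are $0<\theta<\omega_1<\omega_7<2\theta$, and these are all the dominant weights $\lambda\le2\theta$. The pairings we need are listed in Table~\ref{tab:pairings}.

\begin{table}[htbp]
\centering
\begin{tabular}{c|cccc|c}
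\hline
$\lambda$&$\langle\varrho_1,\lambda\rangle$&$\langle\varrho_2,\lambda\rangle$&$\langle\varrho_3,\lambda\rangle$&$\langle\varrho_5,\lambda\rangle$&$\langle\xi,\lambda\rangle$\\
\hline
$\theta$&29&14&9&5&1\\
$\omega_1$&46&22&14&8&2\\
$\omega_7$&57&27&18&10&2\\
$2\theta$&58&28&18&10&2\\
\hline
\end{tabular}
\vspace{1em}
\caption{The nonzero dominant weights with $\langle\xi,\lambda\rangle\le2$.}
\label{tab:pairings}
\end{table}

\subsection{Framed bundles}
Let $\cP$ be a projective line with coordinate $x$ and an orbifold point of order $60$ at $\infty$. Let $E_\psi$ denote the trivial $G$-bundle with $\Gamma$ acting through $\psi$. A \emph{framed bundle} is a $\Gamma$-equivariant $G$-bundle $E$ on $\cP\times C$, together with an equivariant isomorphism with $E_\psi$ over a fixed geometric point at $\infty$.

The nontrivial $G$-bundles on $C$ form the theta divisor of the stack of all bundles. Its pullback is an effective divisor $D(E)$ on $\A^1=\cP\setminus\{\infty\}$, and we put $\deg E=\deg D(E)$. Outside $D(E)$ we have $E=T\times^\Sigma E_\psi$ for a $\Sigma$-torsor $T$ framed at $\infty$. Let $Y_n(g)$ be the space of framed bundles of degree $n$ for which $T$ has total monodromy $g$, and let $Y_n=\coprod_g Y_n(g)$. The group $\Sigma$ acts on $Y_n$ by changing the framing. We have a map
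\[
D:Y_n\longrightarrow\A^{(n)}=\Sym^n(\A^1),
\]
and we write $F_n(g)\subset Y_n(g)$ for the fibre over $n\cdot0$. Put $G_N=G(\C[x]/x^N)$.

\begin{lemma}\label{lem:smooth}
The space $Y_n$ is smooth of dimension $n$. Restriction modulo $x^N$ is a smooth map from $Y_n$ to the stack of equivariant $G_N$-bundles on $C$, and this stack has dimension $0$ along the image.
\end{lemma}

\begin{proof}
Let $p$ be the projection to $\cP$. Since $\g^\Gamma=0$, the complex $(Rp_*\ad E)^\Gamma$ vanishes outside $D(E)$. It is therefore a torsion sheaf in degree $1$. Hence $H^j(\ad E)^\Gamma=0$ for $j\ne1$, and $Y_n$ is smooth. The framing excludes automorphisms.

The length of the torsion sheaf is minus the degree of the complex. We compute it by averaging the equivariant Riemann--Roch formula over the $60$ elements of $\Gamma$. The identity contributes $60n$, since the adjoint representation has Dynkin index $60$. An element $\gamma\neq1$ contributes a linear combination of the degrees of its eigenbundles on $\ad E|_{\cP\times c}$, for $c\in C^\gamma$. These degrees vanish, because $E|_{\cP\times c}$ reduces to the semisimple group $Z(\gamma)$. So the length is $n$.

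Finally, $H^1(\ad E)^\Gamma\to H^1(\ad E/x^N)^\Gamma$ is surjective, and $\chi(\ad E|_{x=0})=\chi(\ad E_\psi)=0$.
\end{proof}

Let $M$ be a smooth variety on which $G_N$ acts with a dense orbit. Let $\mathfrak M$ be the stack of equivariant maps $C\to[M/G_N]$ which meet the dense orbit. A point of $\mathfrak M$ is an equivariant $G_N$-bundle with a section $\varphi$ of the associated $M$-bundle. We write $\cT$ for the pullback by $\varphi$ of the relative tangent bundle.

\begin{lemma}\label{lem:pairs}
The stack $\mathfrak M$ is smooth. The space of pairs $(E,\varphi)$, where $E\in Y_n$ and $\varphi$ is such a section for $E\bmod x^N$, is smooth over $\mathfrak M$ and has dimension $n+\chi(\cT)$.
\end{lemma}

\begin{proof}
Deformations are governed by the complex $\ad E/x^N\to\cT$ in degrees $-1$ and $0$. Its cokernel is torsion and $C$ is a curve, so there are no obstructions. The rest follows from Lemma~\ref{lem:smooth} by base change.
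\end{proof}

\subsection{Modifications and their defect}
Let $\Gr=G(\!(x)\!)/G[[x]]$ be the affine Grassmannian, with ample generator $\cO(1)$. Its $G[[x]]$-orbits $\Gr_\lambda$ have dimension $2\langle\varrho_1,\lambda\rangle$, and their closures $\Gr_{\le\lambda}$ are normal. The orbit $\Gr_\theta$ is a line bundle over $X$, and $\cO(1)$ is pulled back there from the hyperplane bundle. The fixed locus $\Gr^\gamma$ is the affine Grassmannian of $Z(\gamma)$. In it, the orbit of $x^\nu$ has dimension $\sum_\alpha|\langle\alpha,\nu\rangle|$, summed over the positive roots of $Z(\gamma)$. Consequently
\begin{equation}\label{eq:fixed}
\dim(\Gr_{\le\lambda})^\gamma\le2\langle\varrho_d,\lambda\rangle\qquad\text{for $\gamma$ of order $d$.}
\end{equation}

A \emph{modification} of a framed bundle $E$ is a framed bundle $E'$ which agrees with $E$ away from $x=0$. Modifications correspond to equivariant sections $\varphi$ of the $\Gr$-bundle over $C$ associated with $E$, and
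\[
\deg\varphi:=\deg\varphi^*\cO(1)=\deg E'-\deg E .
\]
We say that $\varphi$ has \emph{type} $\lambda$ if it lies generically in $\Gr_\lambda$, and that it \emph{jumps to $\mu$ at $c$} if $\varphi(c)\in\Gr_\mu$ with $\mu<\lambda$.

Choose a resolution $M\to\Gr_{\le\lambda}$ in which the preimage of every smaller Schubert variety is a divisor. We do this functorially for smooth maps \cite{Kol07}, so that $M$ is equivariant. Then $\varphi$ lifts to $M$, and we define its \emph{defect} by
\[
\varepsilon(\varphi)=\deg\varphi-2\chi(\cT).
\]

\begin{proposition}\label{prop:defect}
Let $\varphi$ have type $\lambda$. There are numbers $\varepsilon_c\ge0$, indexed by $C/\Gamma$, such that
\[
\varepsilon(\varphi)\ge2\langle\xi,\lambda\rangle+\sum_c\varepsilon_c ,
\]
with equality if $\varphi$ has no jumps. Let $\gamma$, of order $d$, generate the stabilizer of $c$.
\begin{enumerate}
\item If $\varphi$ does not jump at $c$, then $\varepsilon_c=2\langle\varrho_d,\lambda\rangle-\dim_{\varphi(c)}(\Gr_\lambda)^\gamma$.
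\item If $\varphi$ jumps to $\mu$ at $c$, then $\varepsilon_c\ge2\langle\varrho_d,\lambda-\mu\rangle-2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Trivialize $E$ near $c$ so that $\gamma$ acts by an element of the maximal torus and $\varphi(c)=x^\nu\in\Gr_\mu$, where $\mu\le\lambda$. Near $x^\nu$ the variety $\Gr_{\le\lambda}$ is, torus-equivariantly, a product $A\times W$. Here $A$ is the tangent space of $\Gr_\mu$ and $W$ is the transversal slice. Accordingly $M$ is locally $A\times\wt W$. The slice has symplectic singularities \cite{KWWY14}. Thus the invariant symplectic form on $W\cap\Gr_\lambda$ extends to a regular $2$-form $\omega$ on $\wt W$. Let $\ell_c$ be the order of vanishing of $\varphi^*\det\omega$ at $c$.

The canonical bundle of $\Gr_\lambda$ is equivariantly isomorphic to $\cO(-30)$, since $\sum_{\alpha>0}\langle\alpha,\lambda\rangle\alpha=30\lambda$. By normality, the product of a volume form on $A$ with the top power of $\omega$ is a local generator of $\cO(-30)$ on $A\times W$. Hence $\deg\cT=30\deg\varphi-\frac12\sum_{c\in C}\ell_c$.

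Let $z$ be a local coordinate at $c$ which is an eigenvector of $\gamma$. Choose a local basis $v_j$ of $\cT$, adapted to $A\times\wt W$, and integers $0\le a_j<d$ such that the sections $z^{a_j}v_j$ are invariant. Put $a_c=\sum_ja_j/d$. Riemann--Roch on $C/\Gamma$ reads $\chi(\cT)=\frac1{60}\deg\cT+\dim M-\sum_c a_c$. Therefore
\begin{equation}\label{eq:RR}
\varepsilon(\varphi)=\sum_{c\in C/\Gamma}\Bigl(\frac{\ell_c}{d}+2a_c\Bigr)-2\dim M .
\end{equation}

We claim that the factor $A$ contributes $\dim A-\dim A^\gamma$ to $2a_c$. A root $\alpha$ occurs in $A$ with multiplicity $\max(0,\langle\alpha,\nu\rangle)$, and its exponent satisfies $a(-\alpha)=d-a(\alpha)$ when $a(\alpha)\ne0$. So the difference between the two quantities is
\[
\sum_{a(\alpha)\ne0}\langle\alpha,\nu\rangle\Bigl(\frac{a(\alpha)}d-\frac12\Bigr).
\]
This vanishes, since $Z(\gamma)$ is semisimple and so the weights of each eigenspace of $\gamma$ sum to zero.

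For the factor $\wt W$, consider the Gram matrix of $\omega$ on the sections $z^{a_j}v_j$. Its entries are power series in $z^d$. The order of its determinant in $z^d$ is the remaining part of $\ell_c/d+2a_c$. This order is at least the corank of the matrix at $z=0$. The rank at $z=0$ is the rank $s_c$ of $\omega|_{\wt W^\gamma}$ at $\varphi(c)$. Putting $r_c=\dim A^\gamma+s_c$, we obtain
\[
\ell_c/d+2a_c\ge\dim M-r_c,
\]
with equality if $\mu=\lambda$. Define $\varepsilon_c=2\langle\varrho_d,\lambda\rangle-r_c$. Then \eqref{eq:RR} gives the stated inequality, and (1) is clear.

By \cite[Lemma 2.9]{Kal06}, the restriction of $\omega$ to a subvariety of $\wt W$ is generically pulled back from its image in $W$. Hence $s_c\le\dim W^\gamma$, and $\varepsilon_c\ge0$ by \eqref{eq:fixed}. If $\mu<\lambda$, the preimage of the vertex of $W$ meets $\wt W^\gamma$ in codimension at most one, and $\omega$ restricts to zero on this intersection. So $\omega|_{\wt W^\gamma}$ has rank at most $2$ at its general points, and hence at all of its points. Thus $r_c\le2\langle\varrho_d,\mu\rangle+2$, which is (2).
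\end{proof}

\begin{corollary}\label{cor:defect}
Let $\varphi$ be a modification of type $\lambda\ne0$.
\begin{enumerate}
\item If $\lambda=\theta$ and there are no jumps, then $\deg\varphi=2k$ for an integer $k$, and
\[
\varepsilon(\varphi)=2+2\,\#\{d\in\{2,3,5\}:d\mid k\}.
\]
\item If $\deg\varphi=0$, then $\varepsilon(\varphi)\ge4$. In case of equality, either $\lambda\in\{\omega_1,\omega_7\}$, there are no jumps and all $\varepsilon_c$ vanish, or $\lambda=2\theta$ and all jumps are to $\omega_7$.
\item If $\varphi$ is a modification of $E_\psi$, then $\deg\varphi\ge2\langle\xi,\lambda\rangle$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) At the special orbits, $\dim_{\varphi(c)}(\Gr_\theta)^\gamma$ is $28,18,10$ if $\gamma$ acts nontrivially on the root line under $\varphi(c)$, and $26,16,8$ otherwise. This line is the fibre of $\cO(-2k)$.

(2) Suppose $\lambda=\theta$. Then $\varepsilon(\varphi)=8$ if there are no jumps, and $\varepsilon(\varphi)\ge10$ otherwise. For all other $\lambda$ we have $\langle\xi,\lambda\rangle\ge2$. By Table~\ref{tab:pairings}, when $\langle\xi,\lambda\rangle=2$ the only jump which allows $\varepsilon_c=0$ is from $2\theta$ to $\omega_7$.

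(3) Here $\cT$ is generically generated by global sections, so $H^1(\cT)=0$ and $\chi(\cT)\ge0$.
\end{proof}

\subsection{Components of index two}
Define the \emph{index} of an irreducible component $Z$ of $F_n(g)$ by $i(Z)=n-2\dim Z$. Call a pair $(Z_1,Z_2)$ of components of the same $F_n(g)$ \emph{proper} unless $Z_1=Z_2$ is a point. For a general $(E_1,E_2)$ in the product of a proper pair, $E_2$ is a modification $\varphi$ of $E_1$ of degree $0$ and nonzero type. Lemma~\ref{lem:pairs} gives $\dim Z_1+\dim Z_2\le n+\chi(\cT)$, that is,
\begin{equation}\label{eq:pair}
i(Z_1)+i(Z_2)\ge\varepsilon(\varphi)\ge4 .
\end{equation}
Taking $Z_1=Z_2$, we obtain the following bound.

\begin{corollary}\label{cor:index}
The set $F_1(g)$ is discrete. For $n\ge2$, every component of $F_n(g)$ has index at least $2$.
\end{corollary}

We next construct components of index $2$.

\begin{lemma}\label{lem:exist}
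For every $k\ge1$ prime to $30$ there is an equivariant map $C\to X$ of degree $2k$. For each transposition $\tau\in\Sigma$ there is such a map $\varphi_\tau$ of degree $2$ whose image spans the factor $\mathfrak{sl}_2$ of $\g^\tau$.
\end{lemma}

\begin{proof}
By (a), the conic $X\cap\PP(\mathfrak{sl}_2)$ is equivariantly isomorphic to $C$. This gives $\varphi_\tau$.

Let $k\ge7$. A $5$-cycle has an eigenspace $U\otimes\Lambda^2U$ in $\g$, where $U$ is the five-dimensional irreducible representation of $\mathrm{PGL}_2$. So $X$ contains the product of $\PP(U)$ with the Grassmannian of lines in $\PP(U)$. The tangent lines of the rational normal quartic give an equivariant map of degree $6$ to the second factor. It remains to find an invariant section of $U\otimes\cO(a)$ without zeros, where $a=2k-6$.

A nonzero section cannot vanish on a free orbit if $a<60$. If $a\ge60$, vanishing on a given free orbit imposes five conditions. So a general section can vanish only on special orbits. If $a\ge30$, evaluation on each special orbit is surjective, and its target is nonzero because $U$ contains every character of each stabilizer. The remaining values are $a=8,16,20,28$. By the character table of $\Gamma$, the space of invariant sections has dimension $0,1,1,2,2,3$ for $a=0,4,8,16,20,28$ respectively. In each of the four cases it is therefore larger in degree $a$ than in degrees $a-12$ and $a-20$, as required.
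\end{proof}

Since $X\subset\Gr_\theta$, these maps are modifications of $E_\psi$. By Lemma~\ref{lem:pairs} and Corollary~\ref{cor:defect}(1), they move in families of dimension $k-1$. Thus for every $k>1$ prime to $30$ we obtain a component $Z^{(k)}$ of $F_{2k}(e)$ of index $2$.

\begin{proposition}\label{prop:two}
The $Z^{(k)}$ are the only components of index $2$ of the spaces $F_n(g)$ with $n>2$. The space $F_2(e)$ consists of the fifteen points $\varphi_\tau$.
\end{proposition}

\begin{proof}
We attach a \emph{label} to every proper pair $(Z_1,Z_2)$ of components of index $2$, show that the label determines the pair up to the action of $\Sigma$, and then count labels. Let $(E_1,E_2)\in Z_1\times Z_2$ be general. Equality holds in \eqref{eq:pair}, so Corollary~\ref{cor:defect}(2) leaves two cases.

\smallskip
\emph{Case 1: $\lambda\in\{\omega_1,\omega_7\}$.} The label consists of $\lambda$ and the components of $(\Gr_\lambda)^\gamma$ containing $\varphi(c)$ at the three special orbits. We show that there are at most three such labels.

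Place $\gamma$ in the maximal torus so that $\varrho_d$ is half the sum of the positive roots of $Z(\gamma)$. The component contains $x^\nu$ for a unique $\nu$ which is dominant for $Z(\gamma)$. The condition $\varepsilon_c=0$ says that $\langle\varrho_d,\nu\rangle=\langle\varrho_d,\lambda\rangle$. Thus $\nu$ lies in the orbit of $\lambda$ under the stabilizer of $\varrho_d$ in the Weyl group. Moreover $\nu(\gamma)=1$, because $\varphi^*\cO(1)$ is trivial. A root orthogonal to $\varrho_d$ is not a root of $Z(\gamma)$, so two possible values of $\nu$ cannot differ by a root.

For $\lambda=\omega_1$ and $d=2,3,5$, the orbit has $1,3,5$ elements, and any two of them differ by a root. This leaves at most one label. For $\lambda=\omega_7$, the orbit has $2,1,6$ elements. The two elements for $d=2$ differ by a root. The six elements for $d=5$ form the weights of $\Lambda^2\C^4$ for a subsystem $A_3$, and among any three of these two differ by a root. This leaves at most two labels.

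Let $\mathfrak M^\circ$ be the part of the stack $\mathfrak M$ for $M=\Gr_\lambda$ which has degree $0$ and the given label. Since equality holds in \eqref{eq:pair}, Lemma~\ref{lem:pairs} shows that $Z_1\times Z_2$ dominates a component of $\mathfrak M^\circ$, for every large $N$.

\smallskip
\emph{Case 2: $\lambda=2\theta$.} The convolution of two copies of $\Gr_{\le\theta}$ is proper and birational over $\Gr_{\le2\theta}$, so $\varphi$ lifts to it uniquely. Since all jumps are to $\omega_7$, we obtain a framed bundle $E$ of which $E_1$ and $E_2$ are modifications of type $\theta$ without jumps. They have a common degree $2k\le n$, and we take $k$ as the label.

The two modifications give line subbundles $u_1,u_2:\cO(-2k)\to\ad E|_{x=0}$ consisting of root lines. Two points of $\Gr_\theta$ are in relative position $2\theta$ when their root lines pair nontrivially under the Killing form. They are in position $\omega_7$ when the pairing is zero but the bracket is not. Hence $[u_1,u_2]$ vanishes nowhere, and $f=(u_1,u_2)$ is a nonzero invariant section of $\cO(4k)$.

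Let $M\subset\Gr_\theta\times\Gr_\theta$ be the open set where the bracket is nonzero. It has a dense orbit. By Lemma~\ref{lem:pairs} and Corollary~\ref{cor:defect}(1),
\[
n-2=\dim Z_1\times Z_2\le(n-2k)+2\bigl(k-1-\#\{d\in\{2,3,5\}:d\mid k\}\bigr).
\]
So $k$ is prime to $30$ and equality holds. Thus $Z_1\times Z_2$ dominates a component of the stack $\mathfrak M^\circ\subset\mathfrak M$ on which both degrees are $2k$ and the stabilizers act by conjugates of $\psi$. The invariant forms on $C$ are generated in degrees $12,20,30$, so there are none of degree $4$ or $28$. Therefore $k\ge11$.

\smallskip
\emph{The stack $\mathfrak M^\circ$ is irreducible.} It is smooth, so it suffices to prove that it is connected. Unipotent radicals do not affect this question. In Case~1 we may therefore replace $\mathfrak M^\circ$ by a stack of equivariant bundles for the Levi subgroup of $\lambda$, with trivialized determinant and fixed isotropy types. In Case~2 we may replace it by the stack of triples $(E|_{x=0},u_1,u_2)$.

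In Case~2, the Killing form is a submersion on the variety of pairs of root vectors with nonzero bracket, and each of its fibres is one $G$-orbit. So the map from the stack of triples to the vector space of invariant sections $f$ is smooth, and we may fix a general $f$. At a special point $c$, the possible values of the pair $u_1,u_2$ form an irreducible variety, by the description of the eigenspaces of $\gamma$. This variety is a fixed locus in a homogeneous space, so it is one $Z(\gamma)$-orbit.

In both cases any two objects are now equivariantly isomorphic, locally on $C/\Gamma$. Hence they are the torsors under a smooth affine group scheme on $C/\Gamma$. Its generic fibre is semisimple and simply connected, of type $D_7$, $E_6A_1$ or $E_7$. The stack of such torsors is connected. For parahoric group schemes this is a theorem of Heinloth \cite{Hei10}, and the general case follows by passing to a congruence subgroup scheme of a parahoric one.

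\smallskip
\emph{The label determines the pair up to $\Sigma$.} Two pairs with the same label dominate the same irreducible stack. So they have general members which are isomorphic modulo $x^N$, with $N$ as large as we please. The obstructions to lifting an isomorphism are controlled by $H^1(\ad E)^\Gamma$, which is killed by $x^n$. By Newton's method, for large $N$ there is an isomorphism over $\C[[x]]$ which agrees with the given one modulo $x^{N-n}$, and so respects the sections. It extends over $\cP$, because a $\Sigma$-torsor on $\cP\setminus\{0\}$ is determined by its restriction to the punctured disc. Hence the two members differ only in their framing, and the two pairs are conjugate under $\Sigma$.

\smallskip
\emph{Counting labels.} The pairs $(\varphi_\tau,\varphi_{\tau'})$ with $\tau\neq\tau'$ fall into two $\Sigma$-orbits, and $(Z^{(7)},Z^{(7)})$ gives a third. They have $n<22$, so they use up the labels of Case~1. For $k\ge11$ the pair $(Z^{(k)},Z^{(k)})$ must therefore belong to Case~2. Its intermediate bundle is $E_\psi$, so its label is $k$. Thus all labels are used, and every proper pair of components of index $2$ is conjugate to one of those just listed.

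A component of index $2$ with $n>2$ has positive dimension, and so forms a proper pair with itself. It is therefore conjugate to some $Z^{(k)}$. It equals $Z^{(k)}$, since the listed pairs with $n>2$ are diagonal. In the same way, every point of $F_2(e)$ is one of the $\varphi_\tau$.
\end{proof}

\section{Bubbles and intersection cohomology}\label{sec:compact}

The map $D:Y_n\to\A^{(n)}$ need not be proper. Here we compactify it, and compute the stalks of the intersection complex along the boundary. We normalize $\IC$ to be the constant sheaf in degree $0$ on the smooth locus.

\subsection{The compactification}
Let $\widehat C$ be a connected nodal curve of genus zero with an action of $\Gamma$. Suppose given an equivariant map $\widehat C\to C$ which is an isomorphism on one component and contracts the others. Framed bundles on $\cP\times\widehat C$ are defined as before, and $D(E)$ is the sum of the divisors of the components. This varies algebraically, since $60D(E)$ is the divisor of a determinant of cohomology. Call $E$ \emph{stable} if every contracted component with zero divisor has at least three nodes.

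As in Lemma~\ref{lem:smooth} there are no obstructions, so the stable framed bundles of degree $n$ form a smooth Deligne--Mumford stack. The closure $\wt Y_n$ of $Y_n$ is a union of its connected components.

\begin{lemma}\label{lem:proper}
The map $D:\wt Y_n\to\A^{(n)}$ is proper.
\end{lemma}

\begin{proof}
A stable bundle with divisor $D$ gives a framed $\Sigma$-torsor $T$ on $\cP\setminus D$ and an equivariant stable map $\widehat C\to C\times\Gr(T)$ of bidegree $(1,n)$, and it is determined by these. Here $\Gr(T)$ parametrizes the extensions of $T\times^\Sigma G$ across $D$. For each $D$ there are finitely many $T$. Adjoining a $60$th root of a local coordinate embeds each factor of $\Gr(T)$ equivariantly in $\Gr$. By Corollary~\ref{cor:defect}(3), the main component of $\widehat C$ then maps into a Schubert variety depending only on $n$. The same holds for $\widehat C$, which is connected of bounded degree. So $\wt Y_n$ is of finite type.

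Take a stable bundle over the fraction field of a discrete valuation ring, and suppose that $D$ extends over the ring. After a finite base change, $T$ extends over the complement of $D$, by Abhyankar's lemma and purity of the branch locus. Restrict $E$ to a point of $\widehat C$ and glue the result with $T\times^\Sigma G$. This gives a $G$-bundle outside finitely many closed points of a regular surface, and such a bundle extends. Hence $\Gr(T)$ extends to a twisted Beilinson--Drinfeld Grassmannian, which is ind-projective and carries an action of $\Gamma$. The stable map has a unique limit there, and the limit is equivariant by uniqueness.
\end{proof}

A stable bundle has a \emph{shadow} $(E_0,\mathfrak z)$. Here $E_0$ is its restriction to the main component. The invariant $0$-cycle $\mathfrak z$ on $\A^1\times C$ is $\sum_cD_c\times\{c\}$, where $D_c$ is the divisor of the tree attached at $c$.

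We contract $\wt Y_n$ along the shadows as follows. For $c\in\widehat C$, the framing trivializes $E|_{\cP\times c}$ formally at $\infty$. The subspace $H^0(\A^1\times c,\ad E)$ of the Laurent series at $\infty$ is a point of a Sato Grassmannian, and it determines $E|_{\cP\times c}$. Pl\"ucker coordinates therefore map $\widehat C$ to a projective space. Givental's morphism \cite{Giv96} sends this stable map to a vector of binary forms, taken up to a scalar. This vector records exactly $E_0$ and the projection of $\mathfrak z$ to $C$. Finitely many coordinates suffice, since $\wt Y_n$ is of finite type. Together with $D$ we obtain a proper map to $\PP^N\times\A^{(n)}$. Let
\[
\kappa:\wt Y_n\longrightarrow\ov Y_n
\]
be the first map in its Stein factorization. Then $\ov Y_n$ is normal and projective over $\A^{(n)}$, and it contains $Y_n$ as a dense open set. The two projections of $\mathfrak z$ determine it up to finitely many choices. So the fibres of $\kappa$ are the connected components of the sets with fixed shadow.

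\begin{lemma}\label{lem:factor}
Choose disjoint discs $\Delta_1,\dots,\Delta_r\subset\A^1$, joined to $\infty$ by disjoint paths. Over the divisors with $n_j$ points in $\Delta_j$, where $\sum_j n_j=n$, there is an analytic isomorphism
\[
\ov Y_n(g)\cong\coprod_{g_1\cdots g_r=g}\ \prod_j\ov Y_{n_j}(g_j).
\]
\end{lemma}

\begin{proof}
Restrict a stable bundle to $\Delta_j\times\widehat C$, extend it over $\cP$ by means of its $\Sigma$-torsor, and contract the unstable components. This defines a proper map $\wt Y_n\to\prod_j\ov Y_{n_j}$ over the given divisors. By gluing, it restricts to an isomorphism $Y_n\cong\prod_jY_{n_j}$. The target is normal, so the fibres are connected. The shadow of a bundle determines and is determined by the shadows of its pieces. Hence this map has the same fibres as $\kappa$.
\end{proof}

\subsection{The stalks}
Let $\gamma\in\Gamma$ have order $d\in\{1,2,3,5\}$, and choose a coordinate $z$ on $C$ for which $\gamma$ fixes $0$ and $\infty$. Let $U_{d,m}$ be the space of $\langle\gamma\rangle$-equivariant $G$-bundles on $\PP^1\times C$ of degree $m$, identified with $E_\psi$ along both lines at infinity. Equivalently, it is the space of based maps of degree $m$ from $\PP^1$ to the Kashiwara flag scheme of the maximal parahoric subgroup with reductive quotient $Z(\gamma)$. It is smooth of dimension $60m/d$.

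The construction above, with no trees attached at $z=\infty$, gives a normal variety $\ov U_{d,m}$. It has the factorization property of Lemma~\ref{lem:factor}, now without monodromy. As in \cite{BFG06}, scaling $x$ and $z$ contracts $\ov U_{d,m}$ onto the finite set where $\mathfrak z=m\cdot(0,0)$. So $\IH^*(\ov U_{d,m})$ is the sum of the stalks of $\IC$ on this set, and it is pure.

\begin{lemma}\label{lem:stalk}
Let $\mathfrak z$ consist of the orbits of points $(x_j,c_j)$ with multiplicities $m_j$, where the $c_j$ lie in distinct orbits with stabilizers of orders $d_j$. The sum of the stalks of $\IC$ at the points with shadow $(E_0,\mathfrak z)$ is $\bigotimes_j\IH^*(\ov U_{d_j,m_j})$. As the shadow varies, monodromy only permutes the factors. This holds both on $\ov Y_n$ and on $\ov U_{d,m}$.
\end{lemma}

\begin{proof}
The stable bundles with this shadow form a union of components of a product of spaces of pointed equivariant stable maps to $\Gr$. As $E_0$, the $x_j$ and the orbits of the $c_j$ vary, these form a fibre bundle. Its structure group is a product of the connected groups $Z(\gamma_j)[[x]]$. By the decomposition theorem, $\IC$ is a summand of $R\kappa_*\C$. So the sums of stalks form constant local systems on this parameter space.

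We may therefore assume that the $x_j$ are distinct and lie outside $D(E_0)$. Lemma~\ref{lem:factor} then reduces us to the case $E_0=E_\psi$ with a single orbit. Nearby bundles are trivial on $\PP^1\times c$ for all $c$ outside small discs around this orbit, so they can be cut and glued along $C$. The proof of Lemma~\ref{lem:factor}, applied in this direction, identifies a neighbourhood of our points with a neighbourhood of the contracting set in $\ov U_{d_j,m_j}$.
\end{proof}

For $d=1$ the next result is contained in \cite{BFG06}. We obtain the general case by reversing the argument of \cite{BFK12}.

\begin{proposition}\label{prop:local}
Let $m\ge1$ and $b=60m/d$. Then $\IH^j(\ov U_{d,m})=0$ for $j>b-4$. For $d=1$, the space $\IH^{b-4}(\ov U_{1,m})$ is one-dimensional.
\end{proposition}

\begin{proof}
Let $P_{d,m}(q)$ be the weight polynomial of $\IH^*(\ov U_{d,m})$. By purity it determines the Betti numbers. Put $P_d(t)=\sum_mP_{d,m}t^m$. Let $\Phi_d(t)$ be the generating series of the weight polynomials of the fibres of $D:U_{d,m}\to\A^{(m)}$ over $m\cdot0$.

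We compute the compactly supported cohomology of $\IC$ in two ways. One is Poincar\'e duality. For the other, factorize along $x$, stratify the central fibre by shadows, and use Lemma~\ref{lem:stalk}. The result is
\begin{equation}\label{eq:recursion}
\sum_mq^{60m/d}P_{d,m}(q^{-1})\,t^m=\Bigl(\Phi_d(t)\,P_d(t)\,P_1(t^d)^{q-1}\Bigr)^{q},
\end{equation}
where the powers are plethystic. Translations move the contracting set in a family of dimension $1$, or of dimension $2$ if $d=1$. So the support condition for $\IC$ gives $\deg P_{d,m}\le(b-2)/2$ and $\deg P_{1,m}\le(b-3)/2$. Subject to these bounds, \eqref{eq:recursion} has at most one solution, by induction on $m$.

For based maps to the full flag scheme, the affine Gindikin--Karpelevich formula \cite{BFK12} states that the numbers of $\mathbb F_q$-points of the central fibres have generating series
\[
\prod_{\alpha>0}\Bigl(\frac{1-q^{\operatorname{ht}\alpha-1}s^\alpha}{1-q^{\operatorname{ht}\alpha}s^\alpha}\Bigr)^{\operatorname{mult}\alpha}
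\ \prod_{l\ge1}\prod_{i=1}^8\frac{1-q^{30l-e_i}s^{l\delta}}{1-q^{30l-e_i-1}s^{l\delta}} .
\]
Here $\alpha$ runs over the positive affine roots, $\delta$ is the null root, and the $e_i$ are the exponents of $E_8$. This count is an integral over a unipotent group. As in the classical Gindikin--Karpelevich argument, integrating first over the part lying in the Levi subgroup splits off the factors of the Levi roots. The remaining product, evaluated at the parameter of the trivial representation of $Z(\gamma)$, counts the maps to the partial flag scheme. This evaluation is $s^\alpha=t^{m(\alpha)}$, where $m(\alpha)$ is the coefficient of the simple root outside the Levi subgroup. Polynomial point counts give weight polynomials \cite{Kat08}, so we obtain $\Phi_d$.

The roots with $m(\alpha)=m$ are the weights of an eigenspace of $\gamma$ in $\g$, and their heights are $b/2+\langle\alpha,\varrho_d\rangle$. Decompose this eigenspace under the principal $\mathfrak{sl}_2$ of $Z(\gamma)$. Put
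\[
p_{d,m}(q)=\sum_jq^{\,b/2-1-j},
\]
with one term for each irreducible summand, of dimension $2j+1$. Put $p_{1,m/d}=0$ if $d\nmid m$. For $d=1$ the numbers $j$ are the exponents $e_i$. The sum over the roots telescopes, and the coefficient of $t^m$ in the plethystic logarithm of $\Phi_d$ is
\[
q^{b-1}p_{d,m}(q^{-1})-p_{d,m}(q)-(q-1)\,p_{1,m/d}(q).
\]
It follows that the plethystic exponentials $P_d=\operatorname{Exp}\bigl(\sum_mp_{d,m}t^m\bigr)$ solve \eqref{eq:recursion}.

The nilpotent class with diagram $2\varrho_d$ is distinguished, so every $j$ is a positive integer. Hence this solution has $\deg P_{d,m}\le b/2-2$, and it is the required one. For $d=1$ the value $j=1$ occurs exactly once, while products of two or more terms have smaller degree.
\end{proof}

\section{Higher-degree relations}

By \cite{Ven12}, $V$ is a cocycle twist of the module with basis $v_\tau$, indexed by the transpositions, and braiding $v_\sigma\otimes v_\tau\mapsto-v_{\sigma\tau\sigma}\otimes v_\sigma$. Twisting preserves the bigraded $\Tor$ spaces and does not change the action on components of group degree $e$. We may therefore compute $\Tor$ with this braiding.

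Let $\mathcal L_n$ be the local system, on the space of reduced divisors in $\A^{(n)}$, given by the Hurwitz action of the braid group on $n$-tuples of transpositions. Kapranov and Schechtman \cite[\S3.3]{KS20} prove that
\begin{equation}\label{eq:KS}
\Tor^{\B}_i(\C,\C)_n\cong H^{n-i}\bigl(\A^{(n)},\IC(\mathcal L_n)\bigr),
\end{equation}
compatibly with the group degree and the action of $\Sigma$. Their proof identifies the bar complex with the Cousin complex of the stratification by one real coordinate. In particular, the coproduct of $\Tor$ corresponds to restriction to divisors lying in two disjoint half-planes. By scaling, the right side of \eqref{eq:KS} is also the stalk at $n\cdot0$.

\begin{lemma}\label{lem:one}
The set $F_1(g)$ is a point if $g$ is a transposition, and is empty otherwise.
\end{lemma}

\begin{proof}
A nonzero invariant cycle has degree at least $12$. So $Y_2(e)=\ov Y_2(e)$, and this space is finite over $\A^{(2)}$ by Corollary~\ref{cor:index}. Modulo translations, each of its components is a smooth curve with a scaling action, finite over a line of weight $2$. Hence each component contains one point of $F_2(e)$ and has degree at most $2$. By Proposition~\ref{prop:two}, the general fibre $\coprod_gF_1(g)\times F_1(g^{-1})$ has at most $30$ points.

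We have $F_1(e)=\varnothing$ by Corollary~\ref{cor:defect}(3). The only other classes of $\Sigma$ with at most $30$ elements are two classes of $15$ involutions. So if $F_1(g)$ is nonempty, then it is a point and $g$ is an involution. The braid group fixes $(g,g)$, so every component has degree $1$. Thus the set of these $g$ is isomorphic to $F_2(e)$ as a $\Sigma$-set. An involution with the same centralizer as a transposition $\tau$ is equal to $\tau$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:geometry} and \ref{thm:relations}]
Let $\ov F_n(g)$ be the fibre of $\ov Y_n(g)$ over $n\cdot0$. Stratify it by the degree $n'$ of $E_0$ and by the multiplicities in $\mathfrak z$. Suppose that $\mathfrak z$ has $s_0$ free and $s_1$ special orbits, and put $i'=n'-2\dim F_{n'}(g)$. The stratum has dimension $(n'-i')/2+s_0$. By Lemma~\ref{lem:stalk} and Proposition~\ref{prop:local}, the stalks of $\IC$ on it lie in degrees at most $n-n'-4s_0-4s_1$. So its compactly supported cohomology with coefficients in $\IC$ lies in degrees at most
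\begin{equation}\label{eq:bound}
n-i'-2s_0-4s_1 .
\end{equation}
By Corollary~\ref{cor:index} we have $i'\ge\min(n',2)$. Hence $H^j(\ov F_n(g),\IC)=0$ for $n\ge2$ and $j>n-2$.

By Lemma~\ref{lem:factor}, the stalk of $RD_*\IC$ at a divisor with $r<n$ distinct points therefore vanishes in degrees at least $n-r$. Over the reduced divisors this complex is $\mathcal L_n$, by Lemma~\ref{lem:one}. It is self-dual because $D$ is proper. So it equals $\IC(\mathcal L_n)$, and \eqref{eq:KS} gives Theorem~\ref{thm:geometry}. It also gives
\[
R_{n,g}\cong H^{n-2}\bigl(\ov F_n(g),\IC\bigr).
\]

Let $n>2$. The bound \eqref{eq:bound} equals $n-2$ in only two situations.

In the first, $\mathfrak z=0$ and $F_n(g)$ has a component of index $2$. By Proposition~\ref{prop:two}, this happens exactly when $g=e$ and $n=2k$ with $k$ prime to $30$. The contribution is spanned by the top class of $Z^{(k)}$, which is $\Sigma$-invariant.

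In the second, $E_0=E_\psi$ and $\mathfrak z$ is a multiple of one free orbit. This happens exactly when $g=e$ and $60\mid n$. The shadows are parametrized by the complement $C^\circ$ of three points in $C/\Gamma$. The contribution is $H^2_c(C^\circ)\otimes\IH^{n-4}(\ov U_{1,n/60})$, which is one-dimensional. The group $\Sigma$ acts trivially on it, since it acts on the stalk through the connected group $G$.

The two situations occur for different $n$. In each of them, all other strata of $\ov F_n(e)$ contribute only in degrees at most $n-4$. So no cancellation occurs, and Theorem~\ref{thm:relations} follows.
\end{proof}

To pass to $\FK_6$ we need one fact about syzygies.

\begin{lemma}\label{lem:syzygy}
For $n\in\cD$, the coproduct $\Tor^{\B}_3(\C,\C)_{n+1}\to V\otimes R_n$ is surjective.
\end{lemma}

\begin{proof}
Fix a transposition $\tau$. The fibre of $\ov Y_{n+1}(\tau)$ over $x_1+n\cdot x_2$, where $x_1\ne x_2$, is isomorphic to $\ov F_n(e)$. We must find a class in $\IH^{n-2}(\ov Y_{n+1}(\tau))$ whose restriction to this fibre is nonzero.

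If $n=2k$ with $k$ prime to $30$, take the $(k-1)$st power of an ample class. It restricts to a positive multiple of the top class of $Z^{(k)}$.

Let $60\mid n$. Consider the closed set $\Xi\subset\ov Y_{n+1}(\tau)$ on which $E_0$ has degree $1$ and $\mathfrak z$ is a multiple of one orbit. It is a family of curves over the plane of pairs $(x_1,x_2)$. By Lemma~\ref{lem:stalk}, the groups $H^{n-2}$ of these curves with coefficients in $\IC$ form a constant local system of rank one. By \eqref{eq:bound} and parity, the complement of the central curve in $\ov F_{n+1}(\tau)$ has no compactly supported cohomology in degree $n-1$. So the generator on the central curve extends to $\ov F_{n+1}(\tau)$, and hence to $\ov Y_{n+1}(\tau)$. The resulting class is nonzero on every curve of $\Xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:FK}]
For $n\in\cD$, let $A$ be the quotient of $T(V)$ by the elements of $I$ of degree less than $n$. This is a braided Hopf algebra. By Theorem~\ref{thm:relations}, the lowest component of the kernel of $A\to\B$ has degree $n$ and is spanned by one element $r$. This element is primitive and spans a trivial module.

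We have $\Tor_3^{\B}(\C,\C)=(VI\cap IV)/(VIV+I^2)$, and the coproduct is induced by $VI=V\otimes I\to V\otimes R$. So Lemma~\ref{lem:syzygy} says that $Vr\subseteq rV$ in $A$. Comparing group degrees gives $x_{ij}r=a\,rx_{ij}$ for a scalar $a$, and applying the coproduct of $A$ gives $a=1$. Thus $r$ is central. As observed in \cite{Zha26}, a nonzero primitive element of group degree $e$ generates a polynomial algebra. The algebra $A$ is free over this Hopf subalgebra \cite{HS20}, so $A\cong\C[r]\otimes A/(r)$ as graded Yetter--Drinfeld modules. Letting $n$ run through $\cD$ proves the formula for the Hilbert series, even at the level of graded Yetter--Drinfeld modules.

Let $K=\{y\in\FK_6:(\mathrm{id}\otimes\pi)\Delta(y)=y\otimes1\}$. It is a left coideal subalgebra, stable under the braided adjoint action. Moreover $\FK_6\cong K\otimes\B$, and the augmentation ideal $K^+$ generates $\ker\pi$ \cite{HS20}. By the preceding paragraph, $K$ is trivial and has Hilbert series $\prod_{n\in\cD}(1-t^n)^{-1}$. In particular $K$ has no component of odd degree. So $[V,K]=0$, and $K$ is central. By freeness, $K^+/(K^+)^2$ is the space of minimal generators of $\ker\pi$. Hence $K$ has one generator in each degree $n\in\cD$, and its Hilbert series shows that it is a polynomial algebra.

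The left tensor factors of $\Delta(K)\subseteq\FK_6\otimes K$ span a right coideal concentrated in even degrees. Its image in $\B$ has no component of degree $1$, and so equals $\C$. Thus $K$ is contained in the right coideal $\{y:(\pi\otimes\mathrm{id})\Delta(y)=1\otimes y\}$. The two spaces have the same Hilbert series, so they are equal, and $K$ is a Hopf subalgebra.

Every primitive element of degree greater than $1$ lies in $K$. The Hopf algebra $K$ is the graded dual of the enveloping algebra of a Lie algebra $\mathfrak n$ with one basis element in each degree $n\in\cD$. Its primitive elements are dual to $\mathfrak n/[\mathfrak n,\mathfrak n]$. The elements of $\cD$ below $60$ are all congruent to $2$ modulo $4$, so $[\mathfrak n,\mathfrak n]$ vanishes in degrees below $60$. This completes the proof.
\end{proof}

\end{document}
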